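# Global hyperbolicity of renormalization for unimodal maps with critical exponent near one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the renormalization conjecture for unimodal maps whose critical exponent $\ell>1$ is close to one. The combinatorial types may be taken from any finite set, and also from certain infinite sets of unbounded period. We construct a uniformly hyperbolic renormalization horseshoe with one unstable direction. We show that it attracts, exponentially fast, every infinitely renormalizable smooth map with these combinatorics, with no smallness assumption on the map. We deduce universality in smooth one-parameter families, and we express the asymptotics of the Feigenbaum constants as $\ell\to1$ in terms of topological entropy. The range of exponents depends on the set of types, and the conjecture for arbitrary exponents is not settled here.

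**Table of Contents**

1. Introduction
2. Preliminaries and statements of results
3. Real bounds that are uniform in the exponent
4. The renormalization operator in cross form
5. Proof of the hyperbolic picture
6. One-parameter families
7. A short list of symbols

## 1. Introduction

Feigenbaum [F] and Coullet and Tresser [CT] observed that the scaling laws of period doubling depend only on the order of the critical point. They explained this by a hyperbolic fixed point of a renormalization operator. Nothing in that explanation requires the order to be an integer, and the expected general statement is the following.

**Renormalization Conjecture.** *For every real critical exponent $\ell>1$, the limit set of renormalization with bounded combinatorics is a hyperbolic horseshoe with one unstable direction. It attracts all smooth infinitely renormalizable maps with these combinatorics.*

For $\ell=2$, Lanford [La] established the hyperbolicity of the period-doubling fixed point. The analytic theory for bounded combinatorics is due to Sullivan [Su], McMullen [Mc] and Lyubich [Ly], and de Faria, de Melo and Pinto [FMP] carried it over to $C^r$ maps. Avila and Lyubich [AL] proved convergence of renormalization for all even exponents and all combinatorics. These global results rest on extending the maps to holomorphic branched coverings. Such an extension exists only when $\ell$ is an even integer.

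Less is known for other exponents. Epstein [E] constructed period-doubling fixed points for all $\ell>1$, and Martens [Ma] constructed periodic points of every type. Their methods give neither uniqueness nor hyperbolicity. Cruz and Smania [CS] and Gorbovickis and Yampolsky [GY] treated exponents close to an even integer by perturbing the holomorphic theory. The recent preprint [BR] addresses monotonicity of entropy for real exponents; we do not use it.

The work closest to ours is that of Collet, Eckmann and Lanford [CEL]. They proved that for $\ell$ close to one the period-doubling operator has a hyperbolic fixed point in a space of analytic maps. In this paper we prove the whole conjecture in their regime. We allow arbitrary bounded combinatorics and some unbounded ones, we obtain the entire horseshoe, and the convergence is global in a space of smooth maps.

We should say plainly where this falls short of the conjecture. The types are filtered by an integer $M$, and our theorems hold for $1<\ell<\ell_0(M)$. Every finite set of types is covered by some $M$. We do not obtain one interval of exponents for all types at once, and we prove nothing for exponents far from one.

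The proof has two parts. In §3 we run Sullivan's smallest interval argument with constants independent of $\ell$. This shows that deep renormalizations of any smooth map are within $O(\ell-1)$ of the family $1-s|x|^\ell$.

In §4 we study the operator near that family, where the maps resemble tent maps. A tent map has no restrictive interval of first period $p\ge3$. Such an interval can therefore occur only at a scale where $|x|^{\ell-1}$ differs from $1$ by a definite factor, and this scale is at most $e^{-cp/(\ell-1)}$. This smallness absorbs all the errors, which grow like $C^p$.

We use the nonlinearity as a coordinate, as in [Ma], and we write the operator in Shilnikov's cross form [Sh]. Lemma 4.2 adapts a classical estimate for tent maps (see [MV], [BM]).

## 2. Preliminaries and statements of results

### 2.1. Unimodal maps with a real exponent

Let $I=[-1,1]$ and $\ell=1+\varepsilon$ with $0<\varepsilon\le1$. For $r\ge3$, let $\mathbb U^r$ be the set of maps
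$$f(x)=1-s\,\chi(|x|^\ell),\qquad x\in I,$$
where $0<s\le2$ and $\chi$ is an increasing $C^r$ diffeomorphism of $[0,1]$. Write $N\phi=\phi''/\phi'$, so that $N(\phi\circ\psi)=(N\phi\circ\psi)\,\psi'+N\psi$. We use the coordinates
$$u=\log s,\qquad \nu=N\chi\in C^{r-2}[0,1],$$
and write $f=f_{u,\nu}$. Put $\|\nu\|_k=\max_{i\le k}\sup|\nu^{(i)}|$. Then $e^{-\|\nu\|_0}\le\chi'\le e^{\|\nu\|_0}$, and
$$Nf(x)=\frac{\varepsilon}{x}+\ell\,\operatorname{sgn}(x)\,|x|^{\varepsilon}\,\nu(|x|^\ell).\tag{2.1}$$

Let $\Omega$ be the complex $\frac14$-neighborhood of $[0,1]$. Let $\mathcal A$ be the Banach space of bounded holomorphic functions on $\Omega$ that are real on the real axis, with the supremum norm $\|\cdot\|_\Omega$.

### 2.2. The renormalization operator

Put $x_j=f^j(0)$. The map $f$ is *renormalizable* if there is $p\ge2$ with the following properties, where $\lambda=x_p\neq0$ and $\Delta=[-|\lambda|,|\lambda|]$:

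- the intervals $f^j(\Delta)$, $0\le j<p$, have disjoint interiors;
- $f^p(\Delta)\subset\Delta$.

Taking the least such $p$, we set $Rf(x)=f^p(\lambda x)/\lambda$. Then $R$ preserves $\mathbb U^r$. A renormalizable map has $1<s<2$. We put $U=[0,\log2]$.

Suppose that $u(Rf)\in U$. Let $J_j=f^j(\Delta)$ for $1\le j\le p$, and let $J_0=J_p$. Then $0\in J_0$ and $f(J_j)=J_{j+1}$, with indices modulo $p$. We call these intervals the *cycle* of $f$. Their order on the line defines a unimodal cyclic permutation $\theta$, the *type* of $f$. If $0$ is periodic, we define the cycle $J_j=\{x_j\}$ and its type in the same way.

### 2.3. Combinatorial types

Represent $\theta$ by points $y_0,\dots,y_{p-1}$ on the line. Let $F_\theta$ be the piecewise linear map of their convex hull with $F_\theta(y_j)=y_{j+1}$. Let $m(\theta)$ be the least $m\ge0$ such that $F_\theta^m([y_0,y_j])$ is the whole hull for every $0<j<p$. Define
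$$\Theta_M=\{\theta: m(\theta)\le M\}.$$

The type of period two has $m=0$. The type of a first renormalization of period $p\geq3$ is realized by a tent map of slope greater than $\sqrt2$, and such a map is topologically exact on its core (see [MT], [MS]). Hence *every finite set of types lies in some $\Theta_M$*. For $M\ge2$ the set $\Theta_M$ is infinite, since it contains the types $y_2<y_3<\dots<y_{p-1}<y_0<y_1$ for all $p\geq 3$.

**Lemma 2.1.** *Suppose $f$ has a cycle arranged according to $\theta\in\Theta_M$, and let $H_j$ be the convex hull of $J_0\cup J_j$, where $0<j<p$. Then $f^M(H_j)\supset[f(1),1]$. In particular, if $|f'|\le L$ and $s\ge1$, then $|H_j|\ge L^{-M}$.*

*Proof.* The image of an interval containing some of the $J_i$ contains the hull of the corresponding $J_{i+1}$. This is the rule by which $F_\theta$ acts on intervals. The hull of the whole cycle is $[f(1),1]$, which has length $s$. ∎

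### 2.4. Hyperbolicity of renormalization

In the following theorems, $\eta>0$ and $K\ge1$ are absolute constants and $\kappa=2/3$. For each $M$ there is $\ell_0(M)>1$ such that Theorems 2.2–2.4 hold for all $1<\ell<\ell_0(M)$.

**Theorem 2.2 (Hyperbolic picture).**

1. *For each $(\theta_n)\in\Theta_M^{\mathbb Z}$ there is exactly one sequence $(g_n)_{n\in\mathbb Z}$ in $\mathbb U^3$ such that $g_n$ has type $\theta_n$, $Rg_n=g_{n+1}$ and $\|\nu(g_n)\|_1\le\eta$. We have $\nu(g_n)\in\mathcal A$, and $g_0$ depends continuously on $(\theta_n)$. Let $\mathbb K$ be the set of all these maps $g_0$.*

2. *Let $f\in\mathbb U^3$ be any infinitely renormalizable map with types in $\Theta_M$, and let $g\in\mathbb K$ have the same forward sequence of types. Then there is $C_f$ such that*
$$|u(R^nf)-u(R^ng)|+\|\nu(R^nf)-\nu(R^ng)\|_0\le C_f\,\kappa^n\qquad(n\geq 0).$$

3. *For each sequence in $\Theta_M^{\mathbb N}$, the maps with $\|\nu\|_1\le\eta$ having this sequence of types form a graph $u=\mathcal S(\nu)$. The function $\mathcal S$ is $K$-Lipschitz for $\|\cdot\|_0$.*

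**Theorem 2.3 (Hyperbolicity in a Banach space).** *The operator $R$ is real analytic on a neighborhood of $\mathbb K$ in $\mathbb R\times\mathcal A$. Along each orbit $(g_n)$ of Theorem 2.2 there is a $DR$-invariant splitting $E^s_n\oplus E^u_n$ with $\dim E^u_n=1$. The angle between the two spaces is bounded below, and for all $j\ge0$*
$$\|DR^j|_{E^s_n}\|\le C\kappa^j,\qquad \|DR^j|_{E^u_n}\|\ge C^{-1}\kappa^{-j},$$
*where $C$ is absolute.*

For a constant sequence $\theta$ we obtain a fixed point $g_\theta$. Let $\delta_\theta$ be the modulus of its unstable eigenvalue, and let $\lambda_\theta$ be its scaling factor.

Call a family $u\mapsto f_{u,\gamma(u)}$, $u\in U$, *transversal* if $\gamma:U\to C^2[0,1]$ is of class $C^2$, with $\|\gamma(u)\|_2\le\eta$ and $\|\gamma'(u)\|_1\le1/K$. The family $1-s|x|^\ell$ is transversal.

**Theorem 2.4 (Universality in families).**

1. *In a transversal family, each sequence in $\Theta_M^{\mathbb N}$ occurs for exactly one parameter.*

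2. *Let $\Theta\subset\Theta_M$ be finite. For two transversal families, let $h$ be the bijection between their sets of parameters with types in $\Theta^{\mathbb N}$ that preserves the types. There are $\beta>0$ and a positive Hölder continuous function $\varrho$ such that*
$$|h(a)-h(b)|=\varrho(a)\,|a-b|\,\bigl(1+O(|a-b|^\beta)\bigr).$$
*Thus the Hausdorff dimension of this set does not depend on the family. It lies in $(0,1)$ if $\Theta$ has at least two elements.*

3. *For $\theta\in\Theta_M$, let $W_n$ be the set of parameters at which the map is $n$ times renormalizable with type $\theta$ and $u(R^nf)\in U$. Then $W_n$ is an interval, and $|W_n|/|W_{n+1}|\to\delta_\theta$.*

**Theorem 2.5 (The universal constants).** *Let $\theta$ be a type of period $p\ge3$, and let $h_\theta$ be the topological entropy of $F_\theta$. Then*
$$\lim_{\ell\to1}(\ell-1)\log\delta_\theta=\lim_{\ell\to1}(\ell-1)\log\frac1{|\lambda_\theta|}=(p-1)\,h_\theta .$$

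## 3. Real bounds that are uniform in the exponent

This section reduces the global problem to a local one.

**Proposition 3.1.** *For each $M$ there is $C_M$ with the following property. If $1<\ell\le2$ and $f\in\mathbb U^3$ is infinitely renormalizable with types in $\Theta_M$, then*
$$\limsup_{n\to\infty}\|\nu(R^nf)\|_0\le C_M\,\varepsilon .$$

Write $R^nf(x)=f^{q}(\lambda_nx)/\lambda_n$, where $q=q_n$. The corresponding cycle $J_{j,n}$, $j\in\mathbb Z/q$, consists of the *intervals of level $n$*. The interval $J_{0,n}$ is called central. We say that level $n$ is *$B$-bounded* if:

- $\chi$ has distortion at most $B$ on $[0,|\lambda_n|^\ell]$;
- $f^k$ has distortion at most $B$ on $J_{j,n}$ whenever $1\le j\le j+k\le q$;
- $|J_{j,n}|\le B\operatorname{dist}(J_{j,n},0)$ for $1\le j<q$.

### 3.1. Gaps

**Lemma 3.2.** *Suppose levels $n$ and $n+1$ are $B$-bounded. There is $c=c(B,M)>0$ such that:*

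*(a) every non-central interval of level $n+1$ inside $J_{0,n}$ lies at distance at least $c|\lambda_n|$ from $0$;*

*(b) the intervals of level $n+2$ fill at most a proportion $1-c$ of each interval of level $n$.*

*Proof.* Write $F=R^nf=1-s\chi_F(|x|^\ell)$ and $a=s-1$. Then $B^{-2}\le\chi_F'\le B^2$ and $|F'|\le L:=4B^2$. Let $J_j$ be the cycle of $F$, with period $p$ and scaling factor $\lambda$.

By Lemma 2.1, the endpoint of $J_j$ farther from $0$ has modulus at least $L^{-M}/2$ when $j\ne0$. Together with the third condition at level $n+1$, this gives (a).

For (b) we look for a gap of definite size in $[-a,1]$.

Suppose first that $p\ge3$. Then $J_2\subset[-a,-|\lambda|]$, so $2a\ge L^{-M}$ by Lemma 2.1. Also
$$a-|\lambda|\ge|J_2|\ge B^{-2}|J_1|\ge B^{-4}\lambda^2 .$$
Hence $a-|\lambda|\ge c$. The map $F$ is even, and it is injective on the union of the interiors of the non-central $J_j$. These intervals therefore fill at most half of $\{|\lambda|<|x|<a\}$.

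Suppose next that $F$ and $RF$ both have period two, and put $\hat a=s(RF)-1$. Then $J_0=[-a,\hat aa]$ and $J_1\subset[a,1]$. Since $RF(\hat a)\ge\hat a$, we have $1-\hat a\ge B^{-2}\hat a^2$, so $1-\hat a\geq c$. The gap between $J_0$ and $J_1$ has length at least $(1-\hat a)a$, and also at least $1-(L+1)a$. It is therefore bounded below.

In both cases bounded distortion carries the gap to every interval of level $n$. In the remaining case $RF$ has period at least three, and we apply the first case at level $n+1$. ∎

### 3.2. Distortion

**Lemma 3.3.** *There is an absolute constant $B$ such that all sufficiently deep levels are $B$-bounded.*

*Proof.* Extend $\chi$ to a $C^3$ diffeomorphism of $[0,\infty)$ that is affine near infinity. Then $f$ is defined on $\mathbb R$, and the iterated preimages of a bounded set stay bounded.

The map $|x|^\ell$ has negative Schwarzian derivative, and $\chi$ changes the logarithm of a cross-ratio on an interval $T$ by $O(|T|^2)$. So the Koebe principle [MS, Ch. IV] holds in the following form. Suppose that $f^k$ is a diffeomorphism on $T\supset J$ and that $f^k(T)$ contains a $\tau$-scaled neighborhood of $f^k(J)$. Then $f^k$ has bounded distortion on $J$, and $T$ contains a definite scaled neighborhood of $J$. The bounds depend only on $\tau$ and on
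$$C_f\sum_{i<k}|f^i(T)|^2 .\tag{3.1}$$
In particular they do not otherwise depend on $\ell$.

Fix a level and drop the index $n$. For $1\le i\le q$, let $L_i\supset J_1$ be the maximal interval on which $f^{i-1}$ is monotone. We claim that each component of $f^{i-1}(L_i)\setminus J_i$ is either unbounded or contains an interval of the cycle. Indeed, a finite endpoint of $L_i$ is sent to $0$ by some $f^k$ with $k<i-1$. Then $f^k(L_i)$ contains one half of $\Delta$, and $f$ maps this half onto $J_1$.

Let $J_i$ be the shortest interval of the cycle. By the claim, its open $1$-scaled neighborhood pulls back diffeomorphically to an interval $T\supset J_1$. This neighborhood contains no other interval of the cycle, so the same is true of each $f^k(T)$ with $k<i$. Hence these intervals have intersection multiplicity at most three, and (3.1) is bounded. Thus $T$ contains a definite scaled neighborhood of $J_1$.

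Since $\ell\le2$, the interval $T_0=f^{-1}(T)$ contains $(1+\tau)\Delta$ for a definite $\tau>0$. It contains no non-central interval of the cycle. By the claim, $T_0\subset f^{q-1}(L_q)$. The pull-backs of $T_0$ along the cycle avoid $0$, and again have multiplicity at most three. The Koebe principle now shows that every level is $B_f$-bounded, with $B_f$ depending on $f$.

By Lemma 3.2(b), $\sum_j|J_{j,n}|\to0$. Now repeat the argument, halving the size of each of the two neighborhoods that are pulled back. By the bounds just proved, the pull-back around $J_j$ then has length at most $C_f|J_j|$. So (3.1) tends to zero, and the distortion of $\chi$ near $0$ tends to one. For large $n$ all the constants are therefore absolute. ∎

*Proof of Proposition 3.1.* The function $\nu(R^nf)$ is the nonlinearity of $t\mapsto f^{q-1}(1-s\chi(|\lambda_n|^\ell t))$. By the chain rule, (2.1) and Lemma 3.3, for large $n$ we have
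$$\|\nu(R^nf)\|_0\le C\varepsilon\sum_{j\ne0}\frac{|J_{j,n}|}{\operatorname{dist}(J_{j,n},0)}+C_f\sum_j|J_{j,n}|,$$
with $C$ absolute. The last sum tends to zero.

Each non-central interval of level $n$ lies, for exactly one $i<n$, in a non-central interval of level $i+1$ inside $J_{0,i}$. Suppose all levels from $n_0$ on are $B$-bounded. By Lemma 3.2, the intervals with a given $i\ge n_0$ contribute at most $2c^{-1}(1-c)^{(n-i-1)/2}$ to the first sum, where $c=c(B,M)$. Those with $i<n_0$ contribute an amount that tends to zero. Summing over $i$ proves the proposition. ∎

## 4. The renormalization operator in cross form

We now prescribe the nonlinearity of $f$ and the parameter $v=u(Rf)$, and we solve for the other two coordinates. Define
$$w_\theta=1,\quad U_\theta=[0,\log1.42]\quad\text{if }p=2;\qquad\qquad w_\theta=3,\quad U_\theta=U\quad\text{if }p\ge3 .$$
A dot denotes a first variation.

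**Proposition 4.1.** *There are absolute constants $\eta,K,C$ such that the following holds for each $M$ and all sufficiently small $\varepsilon$.*

*Let $\theta\in\Theta_M$, $\|\nu\|_0\le3\eta$ and $v\in U$. There is exactly one $u=\mathcal U_\theta(\nu,v)$ such that $f_{u,\nu}$ is renormalizable of type $\theta$ and $u(Rf_{u,\nu})=v$. It satisfies $u\in U_\theta$ and $\partial_v\mathcal U_\theta\ne0$. Put $\mathcal N_\theta(\nu,v)=\nu(Rf_{u,\nu})$. If $v\in U_{\theta'}$ and $\alpha=w_{\theta'}/(2w_\theta)$, then:*

*(a) We have*
$$\|\mathcal N_\theta\|\le\alpha\|\nu\|+C\varepsilon$$
*for the norms $\|\cdot\|_0$ and $\|\cdot\|_1$. This also holds for $\|\cdot\|_2$ if $\|\nu\|_1\le3\eta$, and for $\|\cdot\|_\Omega$ if $\|\nu\|_\Omega\le3\eta$.*

*(b) We have*
$$|\dot{\mathcal U}_\theta|\le0.53\,|\dot v|+\frac K{60}\|\dot\nu\|,\qquad \|\dot{\mathcal N}_\theta\|\le\alpha\|\dot\nu\|+\frac{|\dot v|}{10K}.$$
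*Here the norm is $\|\cdot\|_k$ with $k\in\{0,1\}$ and $\|\nu\|_{k+1}\le3\eta$, or $\|\cdot\|_\Omega$ with $\|\nu\|_\Omega\le3\eta$.*

*(c) Fix $\varepsilon$ and $\theta$. On $\{\|\nu\|_2\le3\eta\}\times U$, the quantity $|\partial_v\mathcal U_\theta|$ is bounded below, and $\mathcal U_\theta$ stays away from the ends of $U$. The derivatives of $\mathcal U_\theta$ and $\mathcal N_\theta$, as operators from $C^1\times\mathbb R$ to $\mathbb R$ and to $C^0$, are Lipschitz functions of $(\nu,v)\in C^1\times\mathbb R$.*

In the proof, $o(1)$ denotes a quantity made small by first choosing $\eta$ small and then choosing $\varepsilon$ small in terms of $\eta$ and $M$. It is uniform in $\theta\in\Theta_M$. Constants $C$ are absolute, and constants $C_M$ depend only on $M$. Note that $|f'|\le s(1+o(1))\le3$.

### 4.1. Period two

Put $a=s-1$ and $\phi(x)=\chi(x^\ell)$, and define
$$y(t)=1-s\chi(a^\ell t),\qquad \psi(t)=y(t)^\ell .$$
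Period two means that $\lambda=-a$, that $f(a)=y(1)\ge a$, and that $f^2(a)\le a$. If $s>1.45$, then $y(1)=1-sa+o(1)<a$. So we may assume $1<s\le1.45$, and then $y\ge1/3$ on $[0,1]$.

The parameter of $f^2(\lambda x)/\lambda$ is $e^v=s\,(1-\phi(y(1)))/a$. Therefore
$$v=2u+\varepsilon\log a+A,\qquad A=\log\frac{\chi(a^\ell)}{a^\ell}+\log\frac{1-\phi(y(1))}{1-y(1)} .\tag{4.1}$$
The two quotients are mean slopes, of $\chi$ on $[0,a^\ell]$ and of $\phi$ on a subinterval of $[1/3,1]$. The second derivatives of these functions are $o(1)$. Hence $A=o(1)$, $\partial_uA=o(1)$ and $\|\partial_\nu A\|\le C$. It follows that $\partial_uv\ge1.9$.

Moreover, $v\to-\infty$ as $s\to1$, and $v>\log2$ at $s=1.45$. So each $v\in U$ is taken exactly once, and the first inequality in (b) holds for large $K$.

For this solution, $f^2(a)\le a$ because $v\le\log2$. If $y(1)<a$, then $f$ would map $[y(1),a]\subset[1/3,1]$ into itself with $|f'|>1$, which is impossible. So $f$ is renormalizable with period two.

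If $a\ge0.1$, then (4.1) gives $s^2=e^v+o(1)$. Consequently $s\le1.42$ always, and $s^2\le1.43$ when $v\le\log1.42$. In both cases
$$a+sa=s^2-1\le\alpha-0.07 .\tag{4.2}$$

By the chain rule,
$$\mathcal N_\theta(t)=a^\ell\,\nu(a^\ell t)+\nu(\psi(t))\,\psi'(t)+\varepsilon\,\frac{y'(t)}{y(t)} .\tag{4.3}$$
Here $|\psi'|\le sa+o(1)$ and $\psi''=o(1)$. Also $\psi'''=o(1)$ if $\|\nu\|_1\le3\eta$. Thus (a) follows from (4.2).

Take the first variation of (4.3). It equals $a^\ell\dot\nu(a^\ell t)+\dot\nu(\psi)\psi'$, plus terms that each contain a factor $\varepsilon$, $\nu$ or $\nu'$. In the norms of (b), these terms are $o(1)(\|\dot\nu\|+|\dot u|)$. With (4.2) and the bound on $\dot u$, this gives the second inequality in (b).

The same estimates hold in $\mathcal A$. Indeed, $\operatorname{Re}y\ge1/5$ on $\Omega$, and both $t\mapsto a^\ell t$ and $\psi$ map $\Omega$ into the $\frac15$-neighborhood of $[0,1]$. There Cauchy's estimate controls $\nu'$.

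### 4.2. The speed of the critical orbit

Put $d=3^{-M}/4$. For $s\ge1.4$ and $|x|\ge d/2$ we have $|f'(x)|=s+o(1)\ge1.3$.

**Lemma 4.2.** *Let $s\ge1.4$ and $n\ge2$, and suppose that $|x_j|\ge d$ for $1\le j<n$. Put $D_n=|(f^{n-1})'(1)|$. Then*
$$C^{-1}D_n\le|\partial_sx_n|\le CD_n,\qquad \|\partial_\nu x_n\|\le CD_n .$$

*Proof.* We have $\dot x_1=0$ and $\dot x_{j+1}=f'(x_j)\dot x_j+\dot f(x_j)$. Summing a geometric series gives the upper bounds.

For the lower bound put $\xi_j=\partial_sx_j$, so that $\xi_{j+1}=f'(x_j)\xi_j-\chi(|x_j|^\ell)$. Let $\mu=s-o(1)$ be a lower bound for the $|f'(x_j)|$, and put $\tau=1/(\mu-1)$. Since $0\le\chi\le1$,
$$|\xi_{j+1}|-\tau\ge|f'(x_j)|\,(|\xi_j|-\tau).\tag{4.4}$$

Up to errors $o(1)$, we have $\xi_2=-1$ and $\xi_3=1-2s$.

If $s\ge1.55$, then $|\xi_3|\ge2.1$ and $\tau\le1.82$, up to $o(1)$.

If $1.4\le s\le1.55$, then up to $o(1)$ we have $x_3=1+s-s^2\ge0.14$ and $x_4=1-sx_3\ge0.38$. Hence $\xi_4=3s^2-2s-1\ge2.08$ and $|\xi_5|=s\xi_4+x_4\ge3.29$, while $\tau\le2.5$.

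So $|\xi_{j_0}|-\tau\ge1/5$ for $j_0=3$ or $j_0=5$, and $|\xi_j|\ge0.9$ for $2\le j\le j_0$. Now iterate (4.4). ∎

### 4.3. Periods greater than two

Fix $\theta\in\Theta_M$ of period $p\ge3$, and put
$$\lambda_*=(2\cdot1.3^{-p})^{1/\varepsilon}\le e^{-p/(40\varepsilon)} .$$
For any constant $C_M$ we have
$$C_M^{\,p}\,\lambda_*/\varepsilon^2\longrightarrow0\quad\text{as }\varepsilon\to0,\text{ uniformly in }p .\tag{4.5}$$

**Lemma 4.3.** *Suppose that $0$ is periodic of type $\theta$, or that $f$ is renormalizable of type $\theta$ with $u(Rf)\in U$. Then $s\ge1.41$, $|x_p|\le\lambda_*$, and $|x_j|\ge d$ for $0<j<p$. In the periodic case $|x_j|\ge4d$.*

*Proof.* A map with $s\le1$ has no cycle of period $p\ge 3$ through $0$. Suppose $1<s\le1.41$, and put $a=s-1$. Then $|f'|\le\sqrt2$, so $f$ exchanges the disjoint intervals $[-a,a]$ and $[f(a),1]$. This contradicts the minimality of $p$ in the renormalizable case, and Lemma 2.1 in the periodic case. Hence $s\geq1.41$.

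The bound in the periodic case is Lemma 2.1. In the renormalizable case, that lemma shows that the far endpoint of $J_j$ has modulus $b\ge2d$. So the mean slope of $f$ on $J_j$ is at least $se^{-3\eta}b^\varepsilon\ge1.3$.

Since $|J_1|\ge1.3|\lambda|^\ell$ and $|J_p|\le2|\lambda|$, we get $1.3^p|\lambda|^\varepsilon\le2$. That is, $|\lambda|\le\lambda_*$. Finally $|J_j|\le|J_p|\le2\lambda_*\le d$, which gives $|x_j|\ge d$. ∎

*The parameter $\lambda$.* Fix $\nu$. Let $S_n$ be the set of $s\in[1.4,2]$ such that, for $1\le j<n$, the point $x_j$ has the sign prescribed by $\theta$ and $|x_j|\ge d$. If $S_n$ is an interval, then $x_n$ is strictly monotone on it by Lemma 4.2, so $S_{n+1}$ is an interval. By induction, $S_p$ is an interval on which $\lambda=x_p$ is a coordinate. By Lemma 4.3, it contains every parameter of type $\theta$ with $v\in U$.

The family $s\mapsto f$ is a full family of $C^1$ unimodal maps. So there is a parameter $s_0$ at which $0$ is periodic of type $\theta$ [MS, §II.4]. Lemma 4.2 gives, on $S_p$,
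$$|s-s_0|\le C|\lambda|,\qquad |x_j(s)-x_j(s_0)|\le C|\lambda|\quad(j\le p).\tag{4.6}$$
At $s=2$ we have $x_p=-1$. So no endpoint of $S_p$ is reached while $|\lambda|\le\lambda_*$. Thus $s=s(\nu,\lambda)$ is defined for $|\lambda|\le\lambda_*$, and
$$C^{-1}D_p^{-1}\le|\partial_\lambda s|\le CD_p^{-1},\qquad\|\partial_\nu s\|\le C .\tag{4.7}$$

*The return map.* Put $y_j(t)=f^{j-1}(1-s\chi(t))$ and $g=y_p$, so that $f^p(x)=g(|x|^\ell)$. For $t\in[0,|\lambda|^\ell]$, the point $y_j(t)$ is within $3^p|\lambda|\le d/2$ of $x_j$. Therefore $g'$ has constant sign and $1.3^p\le|g'|\le3^p$.

A renormalization has its maximum at $0$, so we take $\lambda$ and $g'$ of opposite signs. The coordinates of $f^p(\lambda x)/\lambda$ are then
$$v=\varepsilon\log|\lambda|+\log\int_0^1|g'(|\lambda|^\ell t)|\,dt,\qquad \mathcal N_\theta(t)=|\lambda|^\ell\,Ng(|\lambda|^\ell t),\tag{4.8}$$
where
$$Ng=\nu+\sum_{j=1}^{p-1}(Nf\circ y_j)\,y_j' .\tag{4.9}$$

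The points $y_j(t)$ with $j<p$ stay at distance at least $d/2$ from $0$. By (2.1) and the chain rule, the first variation of the integral term in (4.8) is at most $C_M^p(|\dot\lambda|+|\dot s|+\|\dot\nu\|_0)$. With (4.7) and (4.5), this gives
$$\dot v=\varepsilon\,(1+o(1))\,\dot\lambda/\lambda+O\bigl(C_M^p\|\dot\nu\|_0\bigr).\tag{4.10}$$
So $v$ increases strictly with $|\lambda|$. It tends to $-\infty$ as $\lambda\to0$, and it is at least $\log2$ when $|\lambda|=\lambda_*$. Each $v\in U$ is therefore taken exactly once.

*The solution has type $\theta$.* We have $f^p(\Delta)\subset\Delta$ because $v\le\log2$. Any two points of the periodic orbit at $s_0$ are at distance at least $4d\,3^{-p}$, as one sees by iterating until one of them reaches $0$. By (4.5) and (4.6), the intervals $f^j(\Delta)$ are disjoint and arranged according to $\theta$.

Suppose $f$ were renormalizable with a smaller period $p'$. The interval $[-|x_{p'}|,|x_{p'}|]$ would contain $J_0$, and hence also $J_{p'}$. By Lemma 2.1 its $M$-th image would contain $[f(1),1]$, which is impossible.

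*The estimates.* By (4.8) and (4.9), in each of the norms listed in (a) and (b),
$$\|\mathcal N_\theta\|\le C_M^p|\lambda|(1+\|\nu\|),\qquad\|\dot{\mathcal N}_\theta\|\le C_M^p\bigl(|\dot\lambda|+|\lambda||\dot s|+|\lambda|\|\dot\nu\|\bigr).$$
In the analytic case, note that for $t\in|\lambda|^\ell\Omega$ the points $y_j(t)$ stay within $C^p|\lambda|$ of $x_j$. By (4.10) and (4.7),
$$|\dot\lambda|\le\frac{2|\lambda|}{\varepsilon}\bigl(|\dot v|+C_M^p\|\dot\nu\|_0\bigr),\qquad|\dot u|\le C\bigl(|\dot\lambda|+\|\dot\nu\|_0\bigr).$$
Now (4.5) gives (a) and (b), with $K$ absolute.

### 4.4. Proof of (c)

Fix $\varepsilon$ and $\theta$. Since $v\ge0$, formulas (4.1) and (4.8) show that $|\lambda|$ is bounded below. This bounds $|\partial_v\mathcal U_\theta|$ from below.

It also keeps $s$ away from $1$ when $p=2$. When $p\geq 3$, the parameter $s$ stays away from $2$, because $x_p$ is Lipschitz in $s$ and equals $-1$ at $s=2$.

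Finally, by (4.3) and (4.9), the first variation of $\mathcal N_\theta$ is a finite sum of terms. In each term, $\nu$, $\nu'$ or $\dot\nu$ is evaluated at points that depend on $(\nu,v)$ in a Lipschitz way. These terms are Lipschitz in the stated sense, because $\nu''$ and $\dot\nu'$ are bounded. The first variation of $\mathcal U_\theta$ is handled in the same way. This completes the proof of Proposition 4.1. ∎

## 5. Proof of the hyperbolic picture

From now on $\varepsilon$ is small enough for Proposition 4.1, and the various multiples of $\varepsilon$ below are less than $\eta$.

Consider an orbit $f_j=f_{u_j,\nu_j}$, $0\le j\le n$, with types $\theta_0,\dots,\theta_{n-1}\in\Theta_M$ and $u_n\in U$. Put $w_j=w_{\theta_j}$ for $j<n$, and $w_n=3$. The orbit satisfies
$$u_j=\mathcal U_{\theta_j}(\nu_j,u_{j+1}),\qquad\nu_{j+1}=\mathcal N_{\theta_j}(\nu_j,u_{j+1}).\tag{5.1}$$
By Proposition 4.1(a),
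$$\frac{\|\nu_{j+1}\|}{w_{j+1}}\le\frac12\,\frac{\|\nu_j\|}{w_j}+C\varepsilon .\tag{5.2}$$
So the conditions $\|\nu_j\|\le w_j\eta$ propagate forward.

### 5.1. The main estimate

Take two such orbits with the same types, and a norm for which Proposition 4.1(b) applies. Put
$$P_j=K\|\nu_j-\tilde\nu_j\|/w_j,\qquad Q_j=|u_j-\tilde u_j| .$$
Integrating (b) along segments gives
$$Q_j\le0.53\,Q_{j+1}+0.05\,P_j,\qquad P_{j+1}\le0.5\,P_j+0.1\,Q_{j+1}.\tag{5.3}$$
The same inequalities hold for solutions of the linearized equations.

**Lemma 5.1.** *If (5.3) holds for $0\le j<n$, then*
$$\max(P_j,Q_j)\le\kappa^jP_0+\kappa^{n-j}Q_n\qquad(0\le j\le n).$$

*Proof.* Call the right-hand side $Z_j$, and let $t$ be the least number with $\max(P_j,Q_j)\le tZ_j$ for all $j$. Consecutive $Z_j$ differ by a factor of at most $3/2$. So (5.3) gives $P_{j+1}\le0.9\,tZ_{j+1}$ and $Q_j\le0.9\,tZ_j$ for $0\le j<n$. Since $P_0\le Z_0$ and $Q_n\le Z_n$, we get $t\le\max(1,0.9t)$. Hence $t\le1$. ∎

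### 5.2. Proof of Theorem 2.2

*Part 1.* Consider bi-infinite sequences $(\nu_n,u_n)$ with $\|\nu_n\|_\Omega\le w_n\eta$ and $u_n\in U_{\theta_n}$. Give them the metric $\sup_n\max(P_n,Q_n)$. By (5.2) and (5.3), the right-hand sides of (5.1) define a contraction of this complete space, with constant $0.6$. Its fixed point is an orbit of $R$.

By (5.2) this orbit has $\|\nu_n\|_\Omega\le C\varepsilon$, and so $\|\nu_n\|_2\le\eta$ by Cauchy's estimates. Lemma 5.1, applied on $[-n,n]$, gives uniqueness and continuous dependence on the types.

*Part 2.* By Proposition 3.1, $\|\nu(R^nf)\|_0\le\eta$ for all large $n$. Then (5.2) for $\|\cdot\|_1$ shows that $\|\nu(R^nf)\|_1\le\eta$ for all $n\ge n_0$. Apply Lemma 5.1, with the norm $\|\cdot\|_0$, to the orbits of $R^{n_0}f$ and $R^{n_0}g$, and let their length tend to infinity. Since $Q_n\le\log2$, we obtain the estimate.

*Part 3.* Fix $\nu_0$. A sequence $(u_n)\in\prod U_{\theta_n}$ determines the $\nu_n$ through the second equation of (5.1). The first equation then produces a new sequence in $\prod U_{\theta_n}$.

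For two input sequences, (5.3) gives $\sup P_n\le0.2\sup Q_n$. So this map contracts the supremum distance by the factor $0.54$. Its unique fixed point defines $\mathcal S(\nu_0)=u_0$. For two values of $\nu_0$, Lemma 5.1 gives $Q_0\le P_0$. ∎

### 5.3. Proof of Theorem 2.3

Near a point of $\mathbb K$ the type is constant, because $v$ lies in the interior of $U$ and $\partial_v\mathcal U_\theta\ne0$. There $R$ is given by (4.1) and (4.3), or by (4.8). In these formulas $\nu$ is evaluated on a compact subset of $\Omega$, so $R$ is real analytic.

Linearize (5.1) along $(g_n)$. By the contraction argument above, each $\dot\nu_0$ determines a unique bounded solution for $n\ge0$. The initial values of these solutions form a hyperplane $E^s_0$. Likewise, each $\dot u_0$ determines a unique bounded solution for $n\le0$, and their values at time $0$ form a line $E^u_0$.

Define $E^s_n$ and $E^u_n$ by shifting the index. They are invariant by uniqueness. Lemma 5.1 gives the rates, in norms that differ from the original one by a bounded factor. Finally, (5.3) gives $Q_0\le0.6P_0$ on $E^s_0$ and $P_0\le0.6Q_0$ on $E^u_0$. So the two spaces are complementary and uniformly transversal. ∎

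## 6. One-parameter families

### 6.1. The graph transform

Call a curve $\gamma$ over $U$ *admissible* if, for every type $\theta$ and every $u\in U_\theta$,
$$\|\gamma(u)\|_2\le w_\theta\eta,\qquad K\|\gamma'(u)\|_1\le w_\theta .$$
Transversal families are admissible.

Given $\theta\in\Theta_M$ and $v\in U$, the equation $u=\mathcal U_\theta(\gamma(u),v)$ has a unique solution $u=\Phi(v)$, by Proposition 4.1(b). The image of the curve under $R$ is the graph of $\hat\gamma(v)=\mathcal N_\theta(\gamma(\Phi(v)),v)$. Differentiating, we get
$$\Phi'=\frac{\partial_v\mathcal U_\theta}{1-\partial_\nu\mathcal U_\theta\cdot\gamma'},\qquad\hat\gamma'=\partial_v\mathcal N_\theta+\Phi'\,\partial_\nu\mathcal N_\theta\cdot\gamma' .\tag{6.1}$$
Hence $0<|\Phi'|\le0.6$, and $\hat\gamma$ is admissible.

We may iterate this construction. The resulting curves are $C^1$ with values in $C^1[0,1]$, since they are nonlinearities of finite compositions of $C^4$ maps from the original family. A word $\theta_0\dots\theta_{n-1}$ thus gives curves $\gamma_j$ and contractions $\Phi_j$, and its window of parameters is $\Phi_0\circ\dots\circ\Phi_{n-1}(U)$. This proves part 1 of Theorem 2.4, and shows that the $W_n$ are intervals.

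### 6.2. Distortion

Now fix $\ell$ and a finite set $\Theta$. Constants may depend on both. Along an orbit put $\sigma_j=\gamma_j'(u_j)$ and $\mathcal E_j=\log|\Phi_j'(u_{j+1})|$.

Compare two orbits of length $n$ with the same types, which may start on different curves. Lemma 5.1, with the norm $\|\cdot\|_1$, controls the distance between their points.

In the weighted norms $K\|\cdot\|_0/w_j$, the map $\sigma_j\mapsto\sigma_{j+1}$ given by (6.1) has Lipschitz constant at most $0.5\cdot0.53/0.95^2<0.3$. By Proposition 4.1(c), this map and $\mathcal E_j$ are Lipschitz in the base point. Therefore
$$\|\sigma_j-\tilde\sigma_j\|_0+|\mathcal E_j-\tilde{\mathcal E}_j|\le C\bigl(\kappa^jd_0+\kappa^{n-j}Q_n\bigr),\qquad d_0=P_0+\|\sigma_0-\tilde\sigma_0\|_0 .\tag{6.2}$$
If the two orbits start on the same curve, then $d_0\le C\kappa^nQ_n$. In particular, the maps $\Phi_0\circ\dots\circ\Phi_{n-1}$ have uniformly bounded distortion.

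### 6.3. Proof of Theorem 2.4

Let $a,b$ be parameters with types in $\Theta^{\mathbb N}$ that first differ at the index $n$. Windows of different types are disjoint. By Proposition 4.1(c), an infinitely renormalizable parameter lies at a definite distance from the ends of its window. So $|u_n(a)-u_n(b)|\ge c$.

We have
$$|a-b|=\Bigl|\int_{u_n(a)}^{u_n(b)}\exp\Bigl(\sum_{j<n}\mathcal E_j(v)\Bigr)\,dv\Bigr|,\tag{6.3}$$
where $\mathcal E_j(v)$ is taken along the orbit with $u_n=v$. The same formula holds in the second family, and by Lemma 5.1 the limits of integration differ by $O(\kappa^n)$.

For a common value of $v$, (6.2) gives $|\tilde{\mathcal E}_j(v)-\mathcal E_j(v)|\le C\kappa^j$. Also, $\mathcal E_j(v)$ is within $C\kappa^{n-j}$ of its value $\mathcal E_j^a$ along the orbit of $a$, and similarly in the second family. Use the first bound for $j>n/2$ and the second for $j\le n/2$. We obtain
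$$\frac{|h(a)-h(b)|}{|a-b|}=\varrho(a)\bigl(1+O(\kappa^{n/2})\bigr),\qquad\varrho(a)=\exp\sum_{j\ge0}\bigl(\tilde{\mathcal E}_j^{h(a)}-\mathcal E_j^a\bigr).$$

The $\mathcal E_j$ are bounded, so $|a-b|\ge ce^{-Cn}$ by (6.3). Hence $\kappa^{n/2}=O(|a-b|^\beta)$ for some $\beta>0$. Exchanging $a$ and $b$ shows that $\varrho$ is Hölder continuous.

Each window contains its subwindows with relative lengths bounded below, and they omit a definite proportion of it. So the dimension lies in $(0,1)$ when $\Theta$ has at least two elements. This proves part 2.

For part 3, let $a$ be the parameter of constant type $\theta$. Compare its orbit with the fixed point $g_\theta$, carrying the slope of $E^u$. The argument for (6.2) shows that $\mathcal E^a_j\to-\log\delta_\theta$.

Now apply the computation above to the curves $\gamma$ and $\gamma_1$, integrating over all of $U$. The series for $\varrho$ telescopes, and we get
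$$\frac{|W_n(\gamma_1)|}{|W_n(\gamma)|}\longrightarrow\delta_\theta^{-1}\,e^{-\mathcal E_0^a}.$$
Since $W_{n+1}(\gamma)=\Phi_0(W_n(\gamma_1))$, it follows that $|W_{n+1}|/|W_n|\to\delta_\theta^{-1}$. ∎

### 6.4. Proof of Theorem 2.5

The fixed point $g_\theta$ has $\|\nu\|_0\le C\varepsilon$, $|\lambda_\theta|\le\lambda_*$, and $|x_j|\ge d$ for $0<j<p$. So every limit of $g_\theta$ as $\varepsilon\to0$ is a tent map whose turning point is periodic of type $\theta$. The slope of this tent map is $e^{h_\theta}$, and thus $u\to h_\theta$.

Put $v=u$ in (4.8). The integral term tends to $p\,h_\theta$, so
$$\varepsilon\log|\lambda_\theta|\longrightarrow-(p-1)h_\theta .$$
By (6.1), (4.7) and (4.10), $\delta_\theta$ is comparable to $\varepsilon D_p/|\lambda_\theta|$, with absolute constants. Since $1\le D_p\le3^p$, the quantity $\varepsilon\log\delta_\theta$ tends to $(p-1)h_\theta$. ∎

## 7. A short list of symbols

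| Symbol | Meaning |
|---|---|
| $\ell=1+\varepsilon$ | Critical exponent |
| $u=\log s$, $\nu=\chi''/\chi'$ | Coordinates of $f=1-s\chi(\lvert x\rvert^\ell)$ |
| $p$, $\lambda$, $\theta$ | Period, scaling factor and type |
| $J_{j,n}$ | Intervals of level $n$ |
| $\Theta_M$ | Types with covering time at most $M$ |
| $\mathcal U_\theta$, $\mathcal N_\theta$ | Components of $R$ in cross form |
| $w_\theta$, $U_\theta$ | Weight and parameter range of a type |
| $\mathbb K$ | Limit set of renormalization |
| $\delta_\theta$ | Modulus of the unstable eigenvalue at $g_\theta$ |
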